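\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremI}{Theorem I}
\newtheorem*{theoremII}{Theorem II}
\newtheorem*{theoremIII}{Theorem III}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ox}{\otimes}
\newcommand{\g}{\mathsf{g}}
\newcommand{\sS}{\mathtt{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tTh}{\widetilde{\Theta}}
\newcommand{\bTh}{\overline{\Theta}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Inn}{\mathrm{Inn}}
\DeclareMathOperator{\TAut}{TAut}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
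\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}

\title{The classification of twists for small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Drinfeld twists of Lusztig's small quantum group $u_q(\g)$. Here $\g$ is simple of any type and $q$ has odd order $l$, with $l\geq 5$ if $\g$ is not simply laced and $3\nmid l$ in type $G_2$. The variety of twists is a disjoint union of homogeneous vector bundles, one for each alternating bicharacter on the dual of the group of grouplikes. Outside of an explicit list of cases with $l=3,5,7$, every twist is equivalent to exactly one Belavin-Drinfeld twist, under gauge transformations and the action of the algebraic group of $\g$. In each case on the list there are further twists, which we determine as well. This answers a question of Negron and of Davydov, Etingof, and Nikshych.
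\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra with simple roots $\Gamma$, and let $\Theta$ be the corresponding simply connected group. A Belavin-Drinfeld triple is an isometry $T:\Gamma_1\to\Gamma_2$ between subsets of $\Gamma$ such that each $\alpha\in\Gamma_1$ is carried out of $\Gamma_1$ by some power of $T$. These triples are the discrete parameters in the classification of classical $r$-matrices~\cite{BD}. They were quantized over $\C[\![\hbar]\!]$ in~\cite{ESS}, and as dynamical twists at roots of unity in~\cite{EN}. Negron~\cite[Thm.~I]{N1} proved that a triple, together with a compatible bicharacter, gives a twist of the small quantum group $u_q(\g)$. His theorem requires $\g$ to be simply laced and the order of $q$ to be coprime to several determinants.

The group $\Theta$ acts on $\mathrm{rep}(u_q(\g))$~\cite{AG}, and hence on gauge classes of twists. It is asked in~\cite[Question 9.5]{N1} and in~\cite{DEN} whether every twist is obtained from a Belavin-Drinfeld twist through this action. Negron later classified the twists of the quantum Borel subalgebra, away from some small orders~\cite{N2}. For $\g=\mathsf{sl}_2$ all exact module categories are known~\cite{Mom,NSS}. We know of no earlier answer to the question in higher rank.

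In this paper we classify all twists of $u_q(\g)$, or equivalently all fiber functors on $\mathrm{rep}(u_q(\g))$. Throughout, $q$ is a primitive $l$th root of unity, where
\begin{equation}\label{eq:l}
l\geq 3\text{ is odd},\quad l\geq5\text{ if $\g$ is not simply laced},\quad 3\nmid l\text{ in type }G_2.
\end{equation}
We impose no other condition on $l$. Orders which violate~\eqref{eq:l} are not treated.

\subsection*{The variety of twists}

Let $G$ be the group of grouplikes in $u_q(\g)$, $Q$ the root lattice, and $\TT=\mathrm{Hom}(Q,\C^\times)$. Let $\Tw$ be the variety of all twists. It carries an action of a connected algebraic group $\tTh\supset\TT$, generated by the gauge transformations and by the $1$-parameter groups of~\cite[Sect.~9]{N1} which realize the action of $\Theta$. We call two twists \emph{equivalent} if they lie in the same $\tTh$-orbit.

To each alternating bicharacter $\sS$ on $G^\vee$ we attach a finite set $\cR_\sS\subset Q\oplus Q$. It consists of those degrees of the Serre relations of $\g\oplus\g$ which solve a linear equation involving $\sS$ (Definition~\ref{def:R}). We let $V_\sS=\C^{\cR_\sS}$, with $\TT$ acting on the coordinate $(\gamma^+,\gamma^-)$ by the character $\gamma^+-\gamma^-$.

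\begin{theoremI}[\ref{thm:main}]
For each $\sS$ there is a $\TT$-equivariant polynomial map $J_\sS:V_\sS\to\Tw$ with $J_\sS(0)=\sS$, such that
\[
\coprod_{\sS}\ \tTh\times^{\TT}V_\sS\longrightarrow\Tw,\qquad [a,v]\mapsto a\cdot J_\sS(v),
\]
is an isomorphism of varieties. In particular every twist of $u_q(\g)$ is equivalent to some $J_\sS(v)$, where $\sS$ is unique and $v$ is unique up to the action of $\TT$.
\end{theoremI}

The coefficients of $J_\sS$ are found by a finite recursion.

\subsection*{Belavin-Drinfeld twists and exceptional orders}

Write $\chi_\nu\in G^\vee$ for the character $K_\beta\mapsto q^{(\nu,\beta)}$. A \emph{solution} for a triple $T$ is an alternating bicharacter $\sS$ with
\begin{equation}\label{eq:sol}
\sS(\chi_{\alpha-T\alpha},\psi)^2=\psi(K_{\alpha+T\alpha})\qquad\text{for all }\alpha\in\Gamma_1,\ \psi\in G^\vee.
\end{equation}
This says that the pairs $(T\alpha,\alpha)$ lie in $\cR_\sS$. We define the \emph{Belavin-Drinfeld twist} $J_{T,\sS}$ to be the value of $J_\sS$ at the indicator vector of these pairs. Up to equivalence and the substitution $\sS\mapsto\sS^{-1}$, this recovers the twists of~\cite{N1} wherever those are defined (Proposition~\ref{prop:compare}).

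Call $(\g,l)$ \emph{exceptional} in the following cases:
\begin{itemize}
\item $l=3$ and $\g$ is simply laced of rank at least $3$;
\item $l=5$ and $\g$ is of type $B_n$, $C_n$ ($n\geq2$), or $F_4$;
\item $l=7$ and $\g$ is of type $G_2$.
\end{itemize}

\begin{theoremII}
If $(\g,l)$ is not exceptional, then every twist of $u_q(\g)$ is equivalent to $J_{T,\sS}$ for a unique triple $T$ and a unique solution $\sS$. If moreover $l$ is coprime to the determinant of the Cartan matrix, the number of equivalence classes is $\sum_T l^{\binom{|\Gamma-\Gamma_1|}{2}}$.
\end{theoremII}

\begin{theoremIII}
If $(\g,l)$ is exceptional, then $u_q(\g)$ has twists which are not equivalent to any Belavin-Drinfeld twist. The number of equivalence classes is finite for $l=5,7$ and infinite for $l=3$.
\end{theoremIII}

So in types $A$, $D$, $E$ the question has a positive answer for every odd $l\geq5$. The exceptional orders are among those excluded in~\cite{N2}, and are familiar from the lifting theory of pointed Hopf algebras as orders at which Serre relations can deform (cf.~\cite{AS}).

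\subsection*{Methods}

The main step is to connect an arbitrary twist to a bicharacter by a path in $\Tw$. We view the twist as a coaction on a matrix algebra and pass to the associated graded Hopf algebra. There we show that twisted automorphisms can be used to remove the Jacobson radical of any simple comodule algebra. The use of comodule algebras, filtrations, and cocycle deformations goes back to~\cite{EO,Mom}. Near a bicharacter, $\Tw$ is controlled by cohomology, much as in Negron's treatment of the Borel~\cite{N2}. To pass from a neighborhood to a whole component we apply invariant theory to Meir's affine variety of gauge classes~\cite{Me}.

\subsection*{Organization}

Sections~\ref{sect:uq} and~\ref{sect:tw} contain background. We compute cohomology in Section~\ref{sect:coh} and construct the $J_\sS$ in Section~\ref{sect:fam}. Section~\ref{sect:conn} proves the connectedness statement. Theorem I is proved in Section~\ref{sect:main}, and Theorems II and III in Section~\ref{sect:BD}.

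\section{The small quantum group and the doubled Dynkin diagram}\label{sect:uq}

\subsection{The small quantum group}

Let $\Phi$ be the root system. We scale the form so that short roots have $(\alpha,\alpha)=2$, and put $d_\alpha=(\alpha,\alpha)/2$. By~\eqref{eq:l}, $2$ and all $d_\alpha$ are units modulo $l$. All congruences below are modulo $l$.

Let $U_q$ be Lusztig's divided power Hopf algebra, with $K_\alpha^l=1$. The small quantum group $u=u_q(\g)$ is the Hopf subalgebra generated by the $K_\alpha$, $E_\alpha$, $F_\alpha$. Here $K_\alpha E_\beta K_\alpha^{-1}=q^{(\alpha,\beta)}E_\beta$ and
\[
\Delta(E_\alpha)=E_\alpha\ox1+K_\alpha\ox E_\alpha,\qquad \Delta(F_\alpha)=F_\alpha\ox K_\alpha^{-1}+1\ox F_\alpha .
\]
We have $G=\{K_\nu\}\cong Q/lQ$. The torus $\TT$ acts by Hopf automorphisms through the $Q$-grading, and \emph{weight} always refers to this grading. Let $u^+$ be the subalgebra generated by the $E_\alpha$. We use the following known facts.

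\begin{enumerate}
\item[(Q1)] The quantum Frobenius $\Fr:U_q\to U(\g)$ is a Hopf map sending $E_\alpha^{(l)}$, $F^{(l)}_\alpha$ to the Chevalley generators, and $u=\{x:(1\ox\Fr)\Delta(x)=x\ox1\}$. The commutators with $E^{(l)}_\alpha$ and $F_\alpha^{(l)}$ preserve $u$~\cite{Lu,DL,AG}.
\item[(Q2)] The algebra $u^+$ is the Nichols algebra with braiding matrix $(q^{(\alpha,\beta)})$. It is presented by the quantum Serre relations and the relations $E_\beta^l=0$, $\beta\in\Phi^+$~\cite{AS,An}. It has a filtration, compatible with weights, whose associated graded algebra is a skew polynomial ring in the $E_\beta$ modulo their $l$th powers~\cite{DK,GK}.
\end{enumerate}

\begin{lemma}\label{lem:tor}
The weights of $\Tor_n=\Tor_n^{u^+}(\C,\C)$ have height at least $n$.
\begin{enumerate}
\item[(a)] The weights of $\Tor_1$ are the simple roots, with multiplicity one.
\item[(b)] Each weight of a Serre relation occurs in $\Tor_2$ exactly once. The other weights of $\Tor_2$ lie in $l\Phi^+$ and occur at most once.
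\item[(c)] Each weight of $\Tor_3$ is a sum of three distinct positive roots, or has the form $\beta+l\beta'$ with $\beta,\beta'\in\Phi^+$.
\end{enumerate}
The same holds for the subalgebra attached to any subdiagram of $\Gamma$.
\end{lemma}

\begin{proof}
The height bound is clear from the bar complex. The spaces $\Tor_1$ and $\Tor_2$ count minimal generators and relations. By~\eqref{eq:l} the coordinates of the weight of a Serre relation are less than $l$. So no other defining relation has coordinatewise smaller weight, and the Serre relations are minimal. Part (c) follows from the spectral sequence of the filtration in (Q2).
\end{proof}

\subsection{The associated graded Hopf algebra}

Let $I=\Gamma\times\{\pm\}$ be the Dynkin diagram of $\g\oplus\g$, with Cartan matrix $(a_{ij})$. We call its two components the positive and negative \emph{halves}. For $i=(\alpha,\pm)$ put
\[
s_i=\pm1,\qquad d_i=d_\alpha,\qquad g_i=K_\alpha,\qquad\chi_i=\chi_{\pm\alpha},
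\]
and put $x_{(\alpha,+)}=E_\alpha$, $x_{(\alpha,-)}=F_\alpha K_\alpha$. Then $\Delta(x_i)=x_i\ox1+g_i\ox x_i$, and $gx_ig^{-1}=\chi_i(g)x_i$ for $g\in G$.

Let $H$ be the graded Hopf algebra associated to the coradical filtration of $u$. It is the bosonization over $G$ of the Nichols algebra on the $x_i$. It is graded by $\Z^I=Q\oplus Q$, with $x_i$ in degree $e_i$, and we call this the \emph{bidegree}. The triangular decomposition identifies $u$ with $H$ as a coalgebra and as a $\C[G]$-bimodule. So the coalgebra $u$ is bigraded as well. We need one more known fact.

\begin{enumerate}
\item[(Q3)] The Hopf algebra $u$ is the deformation of $H$ by a Hopf $2$-cocycle $\sigma$ which is trivial on $\C[G]\ox\C[G]$~\cite{Di,Ma}.
\end{enumerate}

For $\mu=(\mu^+,\mu^-)$ and $\nu=(\nu^+,\nu^-)$ in $\Z^I$ we write
\[
\wt\mu=\mu^+-\mu^-,\qquad\langle\mu,\nu\rangle=(\mu^+,\nu^+)-(\mu^-,\nu^-),\qquad\eta(\mu)=\sum_is_id_i\mu_i .
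\]
An element of bidegree $\mu$ has weight $\wt\mu$.

\section{Twists and twisted automorphisms}\label{sect:tw}

\subsection{Generalities}

Let $B$ be a finite-dimensional Hopf algebra. A \emph{twist} is a unit $J\in B\ox B$ with
\[
(\Delta\ox1)(J)(J\ox1)=(1\ox\Delta)(J)(1\ox J),\qquad(\epsilon\ox1)(J)=(1\ox\epsilon)(J)=1 .
\]
The Hopf algebra $B^J$ is the algebra $B$ with coproduct $\Delta^J=J^{-1}\Delta(\cdot)J$. An element $X$ is a twist of $B^J$ if and only if $JX$ is a twist of $B$.

A bicharacter on $G^\vee$, viewed as an element of $\C[G]\ox\C[G]$, is a twist. Since $|G|$ is odd, every twist of $\C[G]$ is gauge equivalent to an alternating bicharacter, and a bicharacter is gauge equivalent to its alternating part~\cite{GuK}.

A \emph{twisted automorphism}~\cite{Da} is a pair $(\phi,F)$ of a twist $F$ and a Hopf isomorphism $\phi:B\to B^F$. These form an affine algebraic group $\TAut(B)$, which acts on twists:
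\[
(\phi,F)(\phi',F')=(\phi\phi',F\phi^{\ox2}(F')),\qquad(\phi,F)\cdot J=F\phi^{\ox2}(J).
\]
If $(\phi,F)\cdot J=J'$ then $\phi:B^J\to B^{J'}$ is a Hopf isomorphism.

The group $\TAut(B)$ also acts on $B$-module algebra structures on a fixed vector space. One lets $b$ act as $\phi^{-1}(b)$, and then precomposes the multiplication with the new action of $F^{-1}$. This preserves the $B$-stable ideals and their products. The action on module coalgebra structures is similar, with the comultiplication followed by $F$.

The \emph{gauge group} $B_1^\times$ is the connected group of units $y$ with $\epsilon(y)=1$. It maps to $\TAut(B)$ by $y\mapsto(\Ad y,\Delta(y)(y\ox y)^{-1})$, with finite kernel and normal image. Put $\partial x=\Delta(x)-x\ox1-1\ox x$. The next lemma is the construction of~\cite[Thm.~9.1]{N1}.

\begin{lemma}\label{lem:exp}
Let $B$ be a Hopf subalgebra of $\widetilde B$, and take $\theta\in\widetilde B$ with $\epsilon(\theta)=0$. Suppose that $\ad\theta=[\theta,\cdot\,]$ preserves $B$ and is nilpotent on it. Suppose also that $\partial\theta$ lies in $B\ox B$, has square zero, and commutes with $\theta\ox1$ and $1\ox\theta$. Then $\lambda\mapsto(\exp(\lambda\ad\theta),1+\lambda\,\partial\theta)$ is a $1$-parameter subgroup of $\TAut(B)$.
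\end{lemma}

\begin{proof}
This is the pair attached to the unit $\exp(\lambda\theta)$ of $\widetilde B[\![\lambda]\!]$. So the required identities hold as power series, and they are polynomial in $\lambda$.
\end{proof}

\subsection{The group $\tTh$}

Lemma~\ref{lem:exp} applies to $u\subset U_q$ and $\theta=E^{(l)}_\alpha$, $F_\alpha^{(l)}$. Let $\Inn\subset\TAut(u)$ be the image of the gauge group. Let $\tTh$ be the closed connected subgroup generated by $\Inn$, by these $1$-parameter subgroups, and by $\TT=\{(t,1)\}$.

\begin{proposition}[cf.~\cite{AG,N1,DEN}]\label{prop:group}
The group $\bTh=\tTh/\Inn$ has Lie algebra $\g$. The map $\TT\to\bTh$ is an isogeny onto a maximal torus $\overline\TT$, and the root space $\g_\beta$ has weight $l\beta$. The above $1$-parameter subgroups generate $\bTh$.
\end{proposition}

\begin{proof}
Consider the Lie algebra
\[
\mathfrak l=\{x\in U_q:\epsilon(x)=0,\ [x,u]\subset u,\ \partial x\in u\ox u\}.
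\]
For $x\in\mathfrak l$ we have $(1\ox\Fr)\Delta(x)=x\ox1+1\ox\Fr(x)$. So by (Q1), $\Fr$ maps $\mathfrak l$ onto $\g$ with kernel $u\cap\ker\epsilon$. The assignment $x\mapsto(\ad x,\partial x)$ is a Lie map $\mathfrak l\to\Lie\TAut(u)$, and it takes this kernel onto $\Lie\Inn$.

Lusztig's element $\left[\begin{smallmatrix}K_\alpha;0\\ l\end{smallmatrix}\right]$ acts in an integral weight $\lambda$ by $\lfloor n/l\rfloor$, where $n=(\lambda,\alpha^\vee)$. The remainder of $n$ modulo $l$ is given by a polynomial in $K_\alpha$. Hence $U_q$ contains a primitive element acting by $n$ (cf.~\cite{Le}), and $\Lie\TT$ lies in the image of $\mathfrak l$.

In characteristic zero, $\Lie\tTh$ is generated by the Lie algebras of the generating subgroups. It is therefore the image of $\mathfrak l$, and $\Lie\bTh$ is a quotient of $\g$. As $u$ has no nonzero primitive elements, $\Lie\TT\cap\Lie\Inn=0$. So the quotient is all of $\g$, and the remaining claims follow.
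\end{proof}

Thus $\Theta$ covers $\bTh$, and the $\tTh$-orbits on $\Tw$ are the $\Theta$-orbits on gauge classes considered in~\cite[Question 9.5]{N1}.

\section{Bicharacters and cohomology}\label{sect:coh}

Fix an alternating bicharacter $\sS$ on $G^\vee$. For $\chi\in G^\vee$ define $\sS(\chi)\in G$ by $\psi(\sS(\chi))=\sS(\chi,\psi)$. Put $x_i^\sS=x_i\sS(\chi_i)$ and $g_i^\sS=g_i\sS(\chi_i)^2$.

\begin{definition}\label{def:R}
Let $\Lambda_\sS$ be the kernel of the map $\Z^I\to G$, $e_i\mapsto g_i^\sS$. That is,
\[
\Lambda_\sS=\{\mu:K_{\mu^++\mu^-}\,\sS(\chi_{\wt\mu})^2=1\}.
\]
For $i\ne j$ in $I$ put $\gamma_{ij}=(1-a_{ij})e_i+e_j$. Let $\cR_\sS$ be the set of those vectors $\gamma_{ij}$ which lie in $\Lambda_\sS$.
\end{definition}

\subsection{The cobar complex}

Let $H^n(u^\sS)$ be the cohomology of the cobar complex $(\ker\epsilon)^{\ox n}$ of the coalgebra $u^\sS$. Multiplication by $\sS$ identifies the $2$-cocycles with the Zariski tangent space at $\sS$ to the scheme of twists. The coboundaries correspond to the tangent space to the gauge orbit.

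\begin{lemma}\label{lem:coh}
\begin{enumerate}
\item[(a)] The coradical of $u^\sS$ is $\C[G]$, and the next term of its coradical filtration is $u_1=\C[G]\oplus\bigoplus_i\C[G]x_i$. We have $\Delta^\sS(x_i^\sS)=x_i^\sS\ox1+g_i^\sS\ox x_i^\sS$.
\item[(b)] The part of $H^n(u^\sS)$ of bidegree $\mu$ vanishes unless $\mu\in\Lambda_\sS$. For $\mu\in\Lambda_\sS$ it has the same dimension as $\bigoplus_{a+b=n}(\Tor_a)_{\mu^+}\ox(\Tor_b)_{\mu^-}$.
\end{enumerate}
The analogous statements hold for the Hopf subalgebra generated by $G$ and any subset of the $x_i$.
\end{lemma}

\begin{proof}
Direct calculation gives $\Delta^\sS(x_i)=x_i\ox\sS(\chi_i)^{-1}+g_i\sS(\chi_i)\ox x_i$, and hence the formula in (a). We have $u^\sS=H^\sS$ as coalgebras. The graded Hopf algebra $H^\sS$ is generated in degrees $\leq1$. So is its dual, which is $H^*$ with multiplication rescaled by a bicharacter. Thus $H^\sS$ is the bosonization of the Nichols algebra $\mathfrak B$ on the $x_i^\sS$. This proves (a).

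The braiding matrix of $\mathfrak B$ is $\chi_j(g_i)\sS(\chi_i,\chi_j)^2$. It is twist equivalent to the direct sum of the matrices $(q^{\pm(\alpha,\beta)})$. So the algebra $\mathfrak B^*$ is a twist of $u^+\ox u^+$ by a $2$-cocycle on the grading group $\Z^I$. Such a twist does not change graded dimensions of cohomology. Finally, $H^\sS$-comodules are $G$-graded $\mathfrak B$-comodules. Hence $H^n(u^\sS)$ is the part of $\Ext^n_{\mathfrak B^*}(\C,\C)$ of trivial $G$-degree, and (b) follows from the K\"unneth formula.
\end{proof}

\begin{lemma}\label{lem:Lambda}
\begin{enumerate}
\item[(a)] We have $l\Z^I\subset\Lambda_\sS$, and $\wt:\Lambda_\sS/l\Z^I\to Q/lQ$ is injective.
\item[(b)] We have $\langle\mu,\nu\rangle\equiv0$ for all $\mu,\nu\in\Lambda_\sS$.
\item[(c)] Suppose $\mu_1,\dots,\mu_k\in\Z^I$ satisfy $\langle\mu_a,\mu_b\rangle\equiv0$ for all $a,b$, and that the $\chi_{\wt\mu_a}$ are part of a $\Z/l\Z$-basis of $G^\vee$. Then there are exactly $l^{\binom{|\Gamma|-k}{2}}$ alternating bicharacters $\sS$ with all $\mu_a\in\Lambda_\sS$.
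\end{enumerate}
\end{lemma}

\begin{proof}
If $\mu\in\Lambda_\sS$ and $\mu^+\equiv\mu^-$ then $K_{2\mu^+}=1$. This gives (a). For $\mu\in\Lambda_\sS$ we have
\[
\sS(\chi_{\wt\mu},\chi_{\wt\nu})^2=q^{-(\mu^++\mu^-,\,\nu^+-\nu^-)}.
\]
Multiplying by the same equation with $\mu$ and $\nu$ exchanged gives $q^{2\langle\mu,\nu\rangle}=1$, which is (b). In (c), the conditions prescribe $k$ rows of the matrix of $\sS$. By the same calculation they are compatible with alternation. The remaining block is free.
\end{proof}

\subsection{The set $\cR_\sS$}

Put $f_i=(s_id_i)^{-1}e_i\in(\Z/l\Z)^I$.

\begin{lemma}\label{lem:types}
Let $\gamma=\gamma_{ij}\in\cR_\sS$. Then $\eta(\gamma)\equiv0$, and $\gamma$ is congruent to a unit multiple of $f_i-f_j$. One of the following holds.
\begin{itemize}
\item $\gamma=(\beta,\alpha)$ for simple roots $\alpha,\beta$ of equal length. We call $\gamma$ a \emph{link}.
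\item The vertices $i,j$ are joined by an $m$-fold edge, $l=2m+1$, and $\gamma_{ji}\in\cR_\sS$ as well. We call $\gamma$ an \emph{edge relation}.
\end{itemize}
\end{lemma}

\begin{proof}
One computes $\langle\gamma_{ij},\gamma_{ij}\rangle=2\eta(\gamma_{ij})$. So $\eta(\gamma)\equiv0$ by Lemma~\ref{lem:Lambda}(b), and therefore $\gamma\equiv s_jd_j(f_j-f_i)$.

If $i,j$ lie in different halves then $d_i\equiv d_j$, so $d_i=d_j$. If they are non-adjacent in the same half then $|\eta(\gamma)|=d_i+d_j$, which is not divisible by $l$ by~\eqref{eq:l}. If they are joined by an edge of multiplicity $1$, $2$, or $3$, then $|\eta(\gamma_{ij})|=|\eta(\gamma_{ji})|$ is $3d_i$, $5$, or $7$ respectively. This forces $l=2m+1$, and shows that $\gamma_{ji}$ is also congruent to a multiple of $f_i-f_j$.
\end{proof}

Suppose $i,j$ are joined by an $m$-fold edge, $d_i\geq d_j$, and $l=2m+1$. Then $\gamma_{ij}=2e_i+e_j$ and
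\begin{equation}\label{eq:pair}
\langle\gamma_{ij},e_i\rangle=\pm3m,\qquad\langle\gamma_{ij},e_j\rangle=\pm(2m-2).
\end{equation}
Both numbers are zero modulo $l$ if $l=3$, and both are nonzero if $l=5,7$. For any third vertex $k$ adjacent to $i$ or $j$ we have $\langle\gamma_{ij},e_k\rangle\not\equiv0$.

Let $I_\sS\subset I$ be the union of the supports of the elements of $\cR_\sS$.

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[(a)] Some cocharacter $\tau$ of $\TT$ is positive on $\wt\gamma$ for all $\gamma\in\cR_\sS$.
\item[(b)] If $l\geq5$, or if $\cR_\sS$ has no edge relation, then the links in $\cR_\sS$ are the pairs $(T\alpha,\alpha)$ for a Belavin-Drinfeld triple $T$.
\item[(c)] The support of an edge relation in $\cR_\sS$ is a connected component of the subdiagram $I_\sS$. If $l\geq5$, it does not meet the support of any link in $\cR_\sS$.
\end{enumerate}
\end{lemma}

\begin{proof}
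(a) Otherwise there are integers $n_\gamma\geq0$, not all zero, with $\sum n_\gamma\gamma=(\nu,\nu)$ for some $\nu\in Q$. Let $\Sigma\subset\Gamma$ be the support of $\nu$. The supports of the $\gamma$ with $n_\gamma>0$ are the edges of a graph on $\Sigma\times\{\pm\}$ without isolated vertices. This graph has at most $|\Sigma|$ components. So the differences $f_i-f_j$ along its edges generate a subgroup of $\Lambda_\sS/l\Z^I$ of order at least $l^{|\Sigma|}$. The map $\wt$ sends this subgroup into $\{c\in(\Z/l\Z)^\Sigma:\sum d_\alpha c_\alpha=0\}$, which has order $l^{|\Sigma|-1}$. This contradicts Lemma~\ref{lem:Lambda}(a).

(b) Two links $(\beta,\alpha)$ and $(\beta',\alpha')$ satisfy $(\alpha,\alpha')\equiv(\beta,\beta')$. Suppose $\alpha=\alpha'$ and $\beta\ne\beta'$. The two inner products then differ by $2d_\alpha$ or $3d_\alpha$, so $l=3$ and $\beta,\beta'$ are adjacent. The difference of the links is then congruent to an edge relation, against our assumption. By symmetry, the links form the graph of a bijection $T$.

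For distinct links, each of the two inner products is $0$ or $-\max(d_\alpha,d_{\alpha'})$. Being congruent, they are equal. So $T$ is an isometry, and it has no cycles by (a).

(c) Let $\gamma$ be an edge relation with support $P$. The second claim follows from~\eqref{eq:pair} and Lemma~\ref{lem:Lambda}(b). For the first, suppose $k\in I_\sS-P$ is adjacent to $P$, and take $\gamma'\in\cR_\sS$ with support $\{k,k'\}$. Since $\langle\gamma,\gamma'\rangle\equiv0$ and $\langle\gamma,e_k\rangle\not\equiv0$, we get $\langle\gamma,e_{k'}\rangle\not\equiv0$. So $\gamma'$ is an edge relation in the same half. For $l\geq5$ this is impossible, as $\Gamma$ has only one multiple edge. For $l=3$, equation~\eqref{eq:pair} shows that $k'$ lies outside $P$ and is adjacent to it. Then $\Gamma$ contains a cycle, which is absurd.
\end{proof}

\subsection{Vanishing of obstructions}

Let $u'\subset u$ be the Hopf subalgebra generated by $G$ and the $x_i$ with $i\in I_\sS$.

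\begin{proposition}\label{prop:H3}
No weight of $H^3((u')^\sS)$ lies in $\wt(\Z\cR_\sS)$.
\end{proposition}

\begin{proof}
Suppose there is a nonzero class of bidegree $\mu$, with $\wt\mu=\wt\mu_0$ for some $\mu_0\in\Z\cR_\sS$. By Lemma~\ref{lem:coh}, $\mu\in\Lambda_\sS$. Moreover $\mu^+$ and $\mu^-$ are weights of $\Tor_a$ and $\Tor_b$ for the two halves of $I_\sS$, with $a+b=3$. By Lemma~\ref{lem:Lambda}(a) we have $\mu\equiv\mu_0$, and so $\eta(\mu)\equiv0$. The argument is symmetric in the halves, so we assume $b\leq1$.

If $\cR_\sS$ consists of links then $\hgt\mu^+=\hgt\mu^-$. This contradicts $\hgt\mu^+\geq a>b=\hgt\mu^-$. So there is an edge relation, and $l=2m+1$ is prime.

\emph{The case $b=1$.} If $l=3$ then $\hgt\mu^+\equiv1$, whereas weights of $\Tor_2$ have height congruent to $0$ or $2$. Suppose $l\geq5$. By Lemma~\ref{lem:R}, the supports of the links are disjoint from each other and from those of the edge relations. As $\mu^-$ is a simple root, exactly one link occurs in $\mu_0$ with coefficient $\not\equiv0$. So $\mu^+$ has one or three coordinates which are nonzero modulo $l$. A weight of $\Tor_2$ has zero or two such coordinates, a contradiction.

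\emph{The case $b=0$.} We claim that $\mu$ is congruent to a combination of edge relations in the positive half. For $l\geq5$ this follows from disjointness of supports. For $l=3$, consider the graph whose edges are the supports of the elements of $\cR_\sS$. On each of its components we have $\sum s_i\mu_i\equiv0$. So $\mu$ is congruent to a combination of vectors $e_i-e_j$, with $i\ne j$ positive vertices in one component. Such a vector lies in $\Lambda_\sS$, hence is isotropic. So $i,j$ are adjacent and $e_j-e_i\equiv\gamma_{ij}\in\cR_\sS$. This proves the claim.

By Lemma~\ref{lem:R}(c), the positive half of $I_\sS$ is an orthogonal union of supports of edge relations and a remainder $I_0$. By the K\"unneth formula, for one of these pieces the corresponding part $\nu$ of $\mu^+$ is a weight of $\Tor_1$ or $\Tor_3$. By the claim, $\nu\equiv0$ if the piece is $I_0$, and otherwise $\nu$ is congruent to a multiple of an edge relation. In either case $(\nu,\nu)\equiv0$ and $\eta(\nu)\equiv0$. No root is isotropic modulo $l$. So by Lemma~\ref{lem:tor}, $\nu$ is a sum of three distinct positive roots.

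Then $0<(\nu,\nu)<18m\leq2l^2$. Hence $\nu\notin lQ$, and the piece is not $I_0$. For pieces of type $A_2$, $B_2$, $G_2$, the values of $\eta$ on the positive roots are respectively
\[
1,1,2;\qquad 1,2,3,4;\qquad 1,3,4,5,6,9 .
\]
Three of these add up to a multiple of $l$ only in type $G_2$, as $1+4+9$ or $3+5+6$. In both cases $\nu$ is the half sum $\rho$ of the positive roots. Let $u^{\geq0}=u^+\rtimes\C[G]$. The dual of $(\Tor_3)_\rho$ embeds in
\[
\Ext^3_{u^{\geq0}}(\chi_{-\rho},\C)=\Ext^3_u(u\ox_{u^{\geq0}}\chi_{-\rho},\C).
\]
This group vanishes, since the induced module is the Steinberg module, which is projective.
\end{proof}

\section{Families of twists}\label{sect:fam}

\begin{definition}
Let $\cR\subset\cR_\sS$. An \emph{admissible family} on $\C^\cR\subset V_\sS$ is a $\TT$-equivariant polynomial map $J:\C^{\cR}\to\Tw\cap(u'\ox u')$ with $J(0)=\sS$, such that each $\sS^{-1}\frac{\partial J}{\partial v_\gamma}(0)$ is a cocycle of bidegree $\gamma$ which is not a coboundary.
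\end{definition}

\begin{proposition}\label{prop:exist}
Every admissible family on $\C^\cR$ extends to one on $V_\sS$. In particular, taking $\cR=\emptyset$, there is an admissible family $J_\sS$ on $V_\sS$.
\end{proposition}

\begin{proof}
We construct a twist $X=1+\sum_{\mathbf m\neq0}v^{\mathbf m}X_{\mathbf m}$ of $(u')^\sS$ and put $J_\sS=\sS X$. Here $\mathbf m$ runs over multi-indices, and $X_{\mathbf m}$ is a $2$-cochain of weight $\wt(\sum m_\gamma\gamma)$. The equations for $\mathbf m$ supported in $\cR$ involve only coefficients supported in $\cR$, and for these we keep the given coefficients. By Lemmas~\ref{lem:tor} and~\ref{lem:coh}, $H^2$ is one-dimensional in each bidegree $\gamma\in\cR_\sS$. We take representatives of nonzero classes as the remaining linear coefficients.

Suppose $X$ solves the twist equation modulo terms of degree $\geq n$ in $v$, where $n\geq2$. The associator
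\[
\big((1\ox\Delta^\sS)(X)(1\ox X)\big)^{-1}(\Delta^\sS\ox1)(X)(X\ox1)
\]
is then $1$ up to such terms. By the pentagon identity its coefficients in degree $n$ are $3$-cocycles. Their weights lie in $\wt(\Z\cR_\sS)$, so they are coboundaries by Proposition~\ref{prop:H3}. Bounding cochains of the same weights, with the appropriate sign, provide the $X_{\mathbf m}$ of degree $n$.

By Lemma~\ref{lem:R}(a), the value of $\tau$ on the weight of $X_{\mathbf m}$ is at least $|\mathbf m|$. As $u$ is finite-dimensional, $X$ is a polynomial and $X-1$ is nilpotent. So $X$ is a twist for every value of $v$.
\end{proof}

\section{Connected components of the variety of twists}\label{sect:conn}

\subsection{Removing the radical}

Let $B=H^*$, so that left $B$-module algebras are right $H$-comodule algebras. Let $\xi_i\in B$ be the function supported in bidegree $e_i$ with $\xi_i(x_ig)=1$ for all $g\in G$. Then
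\[
\Delta(\xi_i)=\xi_i\ox1+\chi_i\ox\xi_i,\qquad\psi\xi_i=\psi(g_i)\xi_i\psi\quad(\psi\in G^\vee),
\]
and $B$ is the bosonization over $G^\vee$ of the Nichols algebra on the $\xi_i$. This Nichols algebra is the braided tensor product of the algebras $u^+$ at $q$ and at $q^{-1}$.

Replacing both factors by their divided power forms gives a Hopf algebra $\widetilde B\supset B$. The element $\theta_i=\xi_i^{(l)}$ commutes with $G^\vee$, with $\xi_i$, and with the other tensor factor. By (Q1), $\ad\theta_i$ preserves $B$, and it is nilpotent there for degree reasons. Also
\begin{equation}\label{eq:dtheta}
\partial\theta_i=\sum_{k=1}^{l-1}c_k\,\xi_i^k\chi_i^{l-k}\ox\xi_i^{l-k},\qquad c_k\in\C^\times .
\end{equation}
So Lemma~\ref{lem:exp} gives a $1$-parameter subgroup of the identity component $\TAut(B)^\circ$.

\begin{proposition}\label{prop:ss}
Let $A$ be a finite-dimensional $B$-module algebra with no nonzero nilpotent $B$-stable ideal. Then $a\cdot A$ is a semisimple algebra for some $a\in\TAut(B)^\circ$.
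\end{proposition}

\begin{proof}
The number $r(A)=\dim A/\rad A$ is the rank of the trace form. So it is lower semicontinuous on the variety of module algebra structures on the space $A$. Replace $A$ by a translate for which $r$ is maximal. Let $O$ be the closure of its orbit under $GL(A)\times\TAut(B)^\circ$. Then $O$ is stable under this group, and $r\leq r(A)$ on $O$. We assume $\rad A\neq0$ and derive a contradiction.

\emph{Step 1: a graded degeneration.} Put $\bar A=A/\rad A$. The coaction induces a map of comodule algebras $\iota:A\to\bar A\ox H$, where $H$ coacts on the second factor. Its kernel is a $B$-stable ideal inside $\rad A$, so $\iota$ is injective.

Grade $H$ by giving the $x_i$ pairwise distinct positive integer degrees $w_i$. Let $\phi_t$ be the Hopf endomorphism acting by $t^n$ in degree $n$. Let $A'$ be the limit of the subspaces $(1\ox\phi_t)\iota(A)$ as $t\to0$. It is the span of the lowest degree terms of the elements of $\iota(A)$. It is a graded $B$-module subalgebra of $\bar A\ox H$, and it defines a point of $O$.

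Its degree zero part $A'_0$ is the image of $A$ in $\bar A\ox\C[G]$. Since $\rad A$ is $G^\vee$-stable, $A'_0\cong\bar A$. As $\dim A'=\dim A$, we have $A'\ne A'_0$.

\emph{Step 2: an element of least positive degree.} The operator $\xi_j$ lowers degree by $w_j$. Since $G^\vee$ and the $\xi_j$ generate $H^*$, no nonzero element of positive degree in $\bar A\ox H$ is killed by all the $\xi_j$.

Let $n>0$ be least with $A'_n\neq0$. Then $\xi_jA'_n=0$ unless $w_j=n$. So there is a unique $i$ with $w_i=n$, and $\xi=\xi_i:A'_n\to A'_0$ is injective. Put $\kappa=\chi_i$ and $\zeta=\kappa(g_i)^{-1}$. This $\zeta$ is a primitive $l$th root of unity. For $b\in A'_0$ and $z\in A'_n$ we have
\[
\xi(zb)=\xi(z)b,\qquad\xi(bz)=\kappa(b)\xi(z).
\]
Thus $\xi(A'_n)$ is a nonzero $G^\vee$-stable ideal in the semisimple algebra $A'_0$. It is generated by a $G^\vee$-invariant central idempotent $e\ne0$. Take $y\in A'_n$ with $\xi(y)=e$. Injectivity of $\xi$ shows that $y$ is a $G^\vee$-eigenvector and that
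\begin{equation}\label{eq:y}
\kappa(y)=\zeta y,\qquad ey=ye=y,\qquad by=y\,\kappa(b)\quad(b\in A'_0).
\end{equation}
It follows that $\xi(y^k)=(1+\zeta+\dots+\zeta^{k-1})y^{k-1}$ for $k\geq2$. Hence $\xi^{l-1}(y^{l-1})$ is a nonzero multiple of $e$. Also $y^l$ is killed by all the $\xi_j$, so $y^l=0$.

\emph{Step 3: twisting.} Let $A''\in O$ be the translate of $A'$ by $(\exp\ad\theta_i,1+\partial\theta_i)$. The action of $G^\vee$ is unchanged. By~\eqref{eq:dtheta} the new product is
\[
z*z'=zz'-\sum_{k=1}^{l-1}c_k\,\xi^k\kappa^{l-k}(z)\,\xi^{l-k}(z').
\]
It agrees with the old product if $z$ or $z'$ lies in $A'_0$. Moreover $z*y=zy-c_{l-1}\xi^{l-1}\kappa(z)\,e$. So $y^{*k}=y^k$ for $k<l$, and $y^{*l}=ce$ with $c\neq0$.

The semisimple subalgebra $A'_0\subset A''$ has dimension $r(A)\geq r(A'')$. Therefore $A''=A'_0\oplus\rad A''$. The projection $\pi:A''\to A'_0$ is a $G^\vee$-equivariant algebra map. Put $\bar y=\pi(y)$. By~\eqref{eq:y} we have $\kappa(\bar y)=\zeta\bar y$, and $b\bar y=\bar y\kappa(b)$ for all $b\in A'_0$. Taking $b=\bar y$ gives $\bar y^2=\zeta\bar y^2$, so $\bar y^2=0$. But $\bar y^l=\pi(y^{*l})=ce\neq0$, a contradiction.
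\end{proof}

\subsection{Coactions on matrix algebras}

We recall the standard relation between twists and coactions. Let $\delta:\End(W)\to\End(W)\ox u$ be a comodule algebra structure, with $W\ne0$ finite-dimensional. By the Skolem-Noether theorem, $\delta(b)=U(b\ox1)U^{-1}$ for a unit $U$, which we scale so that $(1\ox\epsilon)(U)=1$. Coassociativity says that
\begin{equation}\label{eq:U}
U_{12}U_{13}=(1\ox\Delta)(U)\,(1\ox J)
\end{equation}
for some $J\in u\ox u$. Expanding $U_{12}U_{13}U_{14}$ in two ways shows that $J$ is a twist. Its gauge class depends only on the isomorphism class of the comodule algebra.

Every twist $J$ occurs in this way. Let $u_J$ be the coalgebra $u$ with coproduct $\Delta(\cdot)J$. Its dual $u_J^*$ is a crossed product with invertible cocycle, hence cleft~\cite[Ch.~7]{Mon}. So the canonical element $U\in u_J^*\ox u$ is invertible. It satisfies~\eqref{eq:U}, and we take for $W$ the regular representation of $u_J^*$.

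\begin{theorem}\label{thm:conn}
Every connected component of $\Tw$ contains an alternating bicharacter.
\end{theorem}

\begin{proof}
Let $J$ be a twist, and $\End(W)$ a corresponding $u$-comodule algebra. By (Q3), deforming products by $\sigma$ is a bijection $A\mapsto A_\sigma$ from $H$-comodule algebras to $u$-comodule algebras, and it preserves costable ideals. Write $\End(W)=A_\sigma$. Then $A$ has no proper nonzero $B$-stable ideal. By Proposition~\ref{prop:ss} some $a_0\cdot A$ is semisimple.

Consider the irreducible variety $P=\TAut(B)^\circ\times\C$. For $(a,t)\in P$, compose the coaction on $a\cdot A$ with the Hopf endomorphism $\phi_t$, and then deform by $\sigma$. This gives an algebraic family $A(a,t)$ of $u$-comodule algebras, with $A(1,1)=\End(W)$. The coaction on $A(a_0,0)$ takes values in $\C[G]$, where $\sigma$ is trivial. So $A(a_0,0)$ is the semisimple algebra $a_0\cdot A$.

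Semisimple algebras are rigid: the isomorphism class of each is Zariski open in the variety of algebra structures. So the set $P^\circ$ where $A(a,t)$ is a matrix algebra is open and nonempty. The same is true of the set where $A(a,t)\cong A(a_0,0)$ as algebras. These two sets meet, so $(a_0,0)\in P^\circ$.

The set $P^\circ$ is connected in the classical topology. Locally on it we can choose an isomorphism $A(a,t)\cong\End(W)$, and then the unit $U$, continuously. Indeed, orbit maps of complex algebraic groups have local holomorphic sections. As the gauge group is connected, the component of $\Tw$ attached to $A(a,t)$ is well defined and locally constant. It is therefore constant.

At $(1,1)$ this is the component of $J$. At $(a_0,0)$ we may take $U\in\End(W)\ox\C[G]$. The resulting twist lies in $\C[G]\ox\C[G]$, and so is gauge equivalent to an alternating bicharacter.
\end{proof}

\section{The classification}\label{sect:main}

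Fix an admissible family $J_\sS$ on $V_\sS$ for each $\sS$. Put $M_\sS=\tTh\times^\TT V_\sS$, and define
\[
\Psi_\sS:M_\sS\to\Tw,\qquad[a,v]\mapsto a\cdot J_\sS(v).
\]
By Lemma~\ref{lem:R}(a), the closure of every $\tTh$-orbit in $M_\sS$ contains $[1,0]$.

\begin{theorem}\label{thm:main}
The maps $\Psi_\sS$ give an isomorphism $\coprod_\sS M_\sS\to\Tw$.
\end{theorem}

We first prove three lemmas.

\begin{lemma}\label{lem:etale}
The map $\Psi_\sS$ is \'etale.
\end{lemma}

\begin{proof}
The \'etale locus is open and $\tTh$-stable, so it suffices to treat $[1,0]$. As $M_\sS$ is smooth, it is enough to show that the differential there is a bijection onto the $2$-cocycles of $u^\sS$. It maps $\Lie\Inn$ bijectively onto the coboundaries, since $u^\sS$ has no nonzero primitive elements. We are left with a $\TT$-equivariant map
\[
\bigoplus_{\beta\in\Phi}\g_\beta\ \oplus\ V_\sS\longrightarrow H^2(u^\sS).
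\]
By Lemmas~\ref{lem:tor} and~\ref{lem:coh} the target has dimension at most $|\Phi|+|\cR_\sS|$. So we need only prove injectivity. The map is injective on $V_\sS$ by admissibility. No weight of $V_\sS$ lies in $lQ$, by Lemma~\ref{lem:Lambda}(a). It remains to show that no $\g_\beta$ maps to zero.

If one did, the Lie algebra of the stabilizer of $\sS$ would contain a nonzero element of weight $l\beta$. The stabilizer acts faithfully on $u^\sS$ by Hopf automorphisms. So we would get a nonzero derivation of $u$ which preserves $u_1$ and shifts weights by $l\beta$. The weights of $u_1$ lie in $\{0\}\cup\pm\Gamma$, and no two of them differ by $l\beta$. Thus the derivation kills $u_1$. This is a contradiction, since $u_1$ generates $u$.
\end{proof}

\subsection{The variety of gauge classes}

We recall Meir's construction~\cite{Me}, in dual form. Let $C$ be the vector space underlying $u$. Let $Y$ be the affine variety of $u$-module coalgebra structures on $C$ for which the map $u\ox C\to C\ox C$, $h\ox c\mapsto hc_1\ox c_2$, is bijective.

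By the normal basis theorem~\cite{KC}, every such module coalgebra is free of rank one over $u$. It is therefore isomorphic to $u_J$ for some twist $J$. The isomorphisms between the $u_J$ are the gauge transformations. Recording only the action and the counit maps $Y$ onto a single $GL(C)$-orbit, with stabilizer $u_1^\times$ and fiber $\Tw$. Hence $Y\cong GL(C)\times^{u_1^\times}\Tw$.

The stabilizer of $u_J$ in $GL(C)$ is the finite group of grouplikes in $u^J$. So all orbits in $Y$ are closed, and the action is proper~\cite[Cor.~2.5]{MFK}. We draw two conclusions.
\begin{itemize}
\item The points of the affine variety $X=Y/\!\!/GL(C)$ are the gauge classes of twists.
\item The gauge action on $\Tw$ is proper.
\end{itemize}
The group $\tTh$ acts on $Y$, commuting with $GL(C)$, and $\Inn$ acts trivially on $X$. So the reductive group $\bTh$ acts on $X$.

\begin{lemma}\label{lem:proper}
The map $\Psi_\sS$ is proper.
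\end{lemma}

\begin{proof}
We use a lemma of Luna~\cite{Lun}. It states that a morphism of affine varieties, equivariant for a reductive group, is finite provided that it has finite fibers, takes closed orbits to closed orbits, and induces a finite map of categorical quotients. We apply it to the map
\[
\overline\Psi:\overline M=\bTh\times^\TT V_\sS\longrightarrow X
\]
induced by $\Psi_\sS$. The points of $\overline M$ are the $\Inn$-orbits in $M_\sS$.

By Lemma~\ref{lem:etale}, the preimage in $M_\sS$ of a gauge orbit has dimension at most $\dim\Inn$. As $\Inn$ acts with finite stabilizers, this preimage is a finite union of orbits. So $\overline\Psi$ has finite fibers. The only closed orbit in $\overline M$ is that of $[1,0]$, so $\overline M/\!\!/\bTh$ is a point. The image of this orbit is the orbit of the class of $\sS$, which is fixed by the maximal torus $\overline\TT$. Such an orbit in an affine variety is closed. (Its orbit under a Borel subgroup is the orbit of a unipotent group, hence closed, and the flag variety is complete.) Therefore $\overline\Psi$ is finite.

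Now let $(m_n)$ be a sequence in $M_\sS$ such that $\Psi_\sS(m_n)$ converges. After passing to a subsequence, its image in $\overline M$ converges. The map $M_\sS\to\overline M$ is open, so $y_n\cdot m_n$ converges for suitable gauge transformations $y_n$. Both $\Psi_\sS(m_n)$ and $y_n\cdot\Psi_\sS(m_n)$ converge. Since the gauge action is proper, $(y_n)$ has a convergent subsequence. Hence so does $(m_n)$.
\end{proof}

\subsection{The fiber over a bicharacter}

\begin{lemma}\label{lem:fiber}
If $\Psi_\sS[a,v]=\sS'$ is an alternating bicharacter, then $\sS'=\sS$ and $[a,v]=[1,0]$.
\end{lemma}

\begin{proof}
Equivariant \'etale maps preserve dimensions of orbits. Applying this to $\Psi_\sS$ and $\Psi_{\sS'}$ at $[1,0]$, we see that the stabilizers of $\sS$ and $\sS'$ both have identity component $\TT$. Applying it at $[a,v]$, we see that $\TT$ fixes $v$, so $v=0$.

Thus $a=(\phi,F)$ takes $\sS$ to $\sS'$ and normalizes $\TT$. By Proposition~\ref{prop:group}, $\phi$ permutes weights through an element $w$ of the Weyl group. The Hopf isomorphism $\phi:u^\sS\to u^{\sS'}$ preserves $u_1$, so $w$ preserves $\Gamma\cup-\Gamma$. Adjacent simple roots have negative inner product, so their images have the same sign. Hence $w\Gamma=\pm\Gamma$.

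Suppose $w\Gamma=-\Gamma$. Take $i=(\alpha,+)$ and $j=(-w\alpha,-)$. By Lemma~\ref{lem:coh}(a), $\phi$ sends $x_i^\sS$ to a multiple of $x_j^{\sS'}$, and sends $g_i^\sS$ to $g_j^{\sS'}$. Then
\[
q^{(\alpha,\alpha)}=\chi_i(g_i^\sS)=\chi_j(g_j^{\sS'})=q^{-(\alpha,\alpha)},
\]
which is false. So $w=1$.

After multiplying $a$ by an element of $\TT$, we may assume that it lies in $\Inn$ and centralizes $\TT$. It comes from a unit $y$ with
\[
\Delta(y)\,\sS=\sS'\,(y\ox y).
\]
The map $u_1^\times\to\Inn$ has finite fibers and $\TT$ is connected, so $y$ has weight zero. By the triangular decomposition, $y$ acts by a scalar $c(\chi)\ne0$ on every vector which is killed by the $E_\alpha$ and has $G$-character $\chi$. Apply the displayed equation to a tensor product of two such vectors. We get
\[
c(\chi\psi)\,\sS(\chi,\psi)=\sS'(\chi,\psi)\,c(\chi)c(\psi).
\]
So $\sS/\sS'$ is both symmetric and alternating. As $|G|$ is odd, $\sS=\sS'$. Now $y$ is grouplike in $u^\sS$. Hence $y\in G$ and $a=(\Ad y,1)\in\TT$.
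\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:etale} and~\ref{lem:proper}, $\Psi_\sS$ is a finite covering of the connected component of $\sS$. By Lemma~\ref{lem:fiber} it has degree one, and distinct $\sS$ give distinct components. By Theorem~\ref{thm:conn} there are no other components.
\end{proof}

As a first application, we extend~\cite[Cor.~8.3]{N1} to all twists.

\begin{corollary}
For every twist $J$, the antipodes $S_J$ of $u^J$ and $S$ of $u$ have the same order, and $\mathrm{Tr}(S_J^n)=\mathrm{Tr}(S^n)$ for all $n\in\Z$.
\end{corollary}

\begin{proof}
The function $J\mapsto\mathrm{Tr}(S_J^n)$ is continuous and $\tTh$-invariant, and every orbit has some $\sS$ in its closure. Since $\sS(\chi^{-1},\chi)=1$ for all $\chi$, we have $S_\sS=S$. So the traces agree. Antipodes of finite-dimensional Hopf algebras have finite order, so the traces determine the order.
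\end{proof}

\section{Belavin-Drinfeld twists and the exceptional cases}\label{sect:BD}

Let $\sS$ be a solution for a triple $T$. Equation~\eqref{eq:sol} says that all $(T\alpha,\alpha)$ lie in $\cR_\sS$. Let $v_T\in V_\sS$ be their indicator vector, so that $J_{T,\sS}=J_\sS(v_T)$. By Theorem~\ref{thm:main}, the stabilizer of $J_{T,\sS}$ in $\tTh$ is
\[
\{t\in\TT:t(T\alpha)=t(\alpha)\text{ for all }\alpha\in\Gamma_1\}.
\]
It contains the image of the regular cocharacter $\rho^\vee$ given by the height. Note also that the $T\alpha-\alpha$, together with $\Gamma-\Gamma_1$, form a basis of $Q$.

\begin{lemma}\label{lem:exc}
Some $\cR_\sS$ contains an edge relation if and only if $(\g,l)$ is exceptional.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:types} we may assume that $\Gamma$ has an $m$-fold edge with $l=2m+1$. Let $\gamma=\gamma_{ij}$ be supported on such an edge. It is isotropic and nonzero modulo the prime $l$. If $\chi_{\wt\gamma}\ne1$ then $\gamma$ lies in some $\Lambda_\sS$, by Lemma~\ref{lem:Lambda}(c). If $\chi_{\wt\gamma}=1$ then it lies in none, by Definition~\ref{def:R}. By~\eqref{eq:pair} and the remarks following it, the second case occurs exactly when $\g=\mathsf{sl}_3$.
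\end{proof}

\begin{proof}[Proof of Theorem II]
By Lemmas~\ref{lem:exc} and~\ref{lem:R}(b), each $\cR_\sS$ is the graph of a triple. Its subsets are the graphs of the triples for which $\sS$ is a solution. The weights of $V_\sS$ are linearly independent, so the $\TT$-orbit of a vector is determined by its support. The first claim now follows from Theorem~\ref{thm:main}.

If $l$ is coprime to the determinant of the Cartan matrix, then $\nu\mapsto\chi_\nu$ identifies $Q/lQ$ with $G^\vee$. Lemma~\ref{lem:Lambda}(c), applied to the pairs $(T\alpha,\alpha)$, counts the solutions for $T$.
\end{proof}

A finite-dimensional Hopf algebra whose representation category is tensor equivalent to $\mathrm{rep}(u)$ is isomorphic to a twist of $u$~\cite[Thm.~2.2]{NS}. So we have the following.

\begin{corollary}
Suppose $(\g,l)$ is not exceptional. Every finite-dimensional Hopf algebra whose representation category is tensor equivalent to $\mathrm{rep}(u_q(\g))$ is isomorphic to one of the finitely many $u_q(\g)^{J_{T,\sS}}$.
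\end{corollary}

\begin{proof}[Proof of Theorem III]
By Lemma~\ref{lem:exc}, some $\cR_\sS$ contains edge relations $\gamma_{ij}$ and $\gamma_{ji}$. Their weights span the same rational subspace as the two simple roots on the edge. Take $v\in V_\sS$ with both of these coordinates nonzero. The stabilizer of $J_\sS(v)$ is the stabilizer of $v$ in $\TT$. Its identity component is killed by a simple root, so it contains no regular cocharacter. Hence $J_\sS(v)$ is not equivalent to any twist fixed by $\rho^\vee$. In particular it is not equivalent to a Belavin-Drinfeld twist.

Suppose $l=5$ or $7$. For every $\sS$ the links have independent weights, by Lemma~\ref{lem:R}(b). Edge relations occur in at most one half, by Lemma~\ref{lem:R}(a). Consider the map $Q\to\Z^2$ which adds up the short and the long coordinates separately. It kills the weights of the links, and sends the weights of the two edge relations to independent vectors. So the weights of $V_\sS$ are independent. The equivalence classes of twists therefore correspond to the finitely many pairs $(\sS,\cR)$ with $\cR\subset\cR_\sS$.

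Suppose $l=3$, and choose a subdiagram $\alpha_1-\alpha_2-\alpha_3$ of type $A_3$. The links $(\alpha_1,\alpha_3)$ and $(\alpha_2,\alpha_3)$ are isotropic, and their pairing is $-3\equiv0$. The Cartan matrix of $A_3$ is invertible modulo $3$, so $\chi_{\alpha_1-\alpha_3}$ and $\chi_{\alpha_2-\alpha_3}$ are independent. By Lemma~\ref{lem:Lambda}(c), some $\Lambda_\sS$ contains both links. Then $\cR_\sS$ contains
\[
(\alpha_1,\alpha_3),\quad(\alpha_2,\alpha_3),\quad(2\alpha_1+\alpha_2,0),\quad(\alpha_1+2\alpha_2,0).
\]
The four weights span a lattice of rank three. So $\TT$ has infinitely many orbits on $V_\sS$.
\end{proof}

\subsection{Comparison with Negron's twists}

Suppose that $\g$, $l$, and $T$ satisfy the hypotheses of~\cite[Sect.~1.2]{N1}. For a solution $\sS_0$ of his equation (EQ--S), Negron's twist is
\[
J^{N}_{T,\sS_0}=(T_+\ox1)(R)\cdots(T_+^n\ox1)(R)\,\sS_0^{-1}\Omega_{L^\perp}^{-1/2}\prod_{k=1}^n(T^k\ox1)(\Omega)^{-1}.
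\]
Here $R$ is the $R$-matrix, $\Omega$ is its Cartan factor, and $\Omega_{L^\perp}$ is a symmetric bicharacter. The map $T_+$ sends $E_\alpha$ to $E_{T\alpha}$ for $\alpha\in\Gamma_1$ and kills the other $E_\alpha$, and $n$ is its nilpotence degree.

\begin{proposition}\label{prop:compare}
\begin{enumerate}
\item[(a)] The map $\sS_0\mapsto\sS=\sS_0^{-1}$ is a bijection from Negron's solutions to the solutions of~\eqref{eq:sol}. The twist $J^N_{T,\sS_0}$ is gauge equivalent to $J_\sS(v_T)$ for some admissible family $J_\sS$.
\item[(b)] For any $(\g,l)$ which is not exceptional, the equivalence class of $J_\sS(v_T)$ does not depend on the admissible family.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The weights of $J^N_{T,\sS_0}$ have the form $\sum_{\alpha\in\Gamma_1}m_\alpha(T\alpha-\alpha)$ with $m_\alpha\geq0$. Let $J_{\mathbf m}$ be the corresponding components, and put $J(v)=\sum v^{\mathbf m}J_{\mathbf m}$ for $v\in\C^{\Gamma_1}$. For $v$ in the open torus, $J(v)$ is a $\TT$-translate of $J^N_{T,\sS_0}$. So the twist equation holds for all $v$.

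The constant term is $J_0=\sS_0^{-1}\Omega_{L^\perp}^{-1/2}$, and $J_0^{-1}J(v)$ is unipotent. A gauge transformation in $\C[G]$ turns the constant term into $\sS$. After it, the coefficient of $v_\alpha$ is $E_{T\alpha}\ox F_\alpha$ times a unit of $\C[G]\ox\C[G]$.

The resulting cocycle has bidegree $(T\alpha,\alpha)$. It is not a coboundary, because the coproduct of a nonzero element of $E_{T\alpha}F_\alpha\C[G]$ has a nonzero component in $F_\alpha\C[G]\ox E_{T\alpha}\C[G]$. By Lemma~\ref{lem:coh}(b), $(T\alpha,\alpha)\in\Lambda_\sS$, so $\sS$ solves~\eqref{eq:sol}. Both sets of solutions have $l^{\binom{|\Gamma-\Gamma_1|}{2}}$ elements, by~\cite[Lem.~3.2]{N1} and Lemma~\ref{lem:Lambda}(c). Finally, the gauged family is admissible, and it extends to $V_\sS$ by Proposition~\ref{prop:exist}.

(b) Let $J'_\sS$ be a second admissible family. Consider the composite of $\Psi_\sS^{-1}\circ J'_\sS$ with the projection $M_\sS\to\bTh/\overline\TT$. Since $\rho^\vee$ acts trivially on $V_\sS$, this map takes values in the finite set of $\rho^\vee$-fixed points. It is therefore constant, equal to the base point.

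So $J'_\sS(v_T)$ is gauge equivalent to $J_\sS(v)$ for some $v$. By Theorem~\ref{thm:main} for the two families, the stabilizers of $v_T$ and $v$ in $\TT$ have the same image in $\bTh$. Hence they have the same identity component. As the weights of $V_\sS$ are independent, $v$ and $v_T$ have the same support, and so $v\in\TT v_T$.
\end{proof}

\end{document}
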